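\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bq}{\bar q}
\newcommand{\loc}[1]{[\![#1]\!]}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Partial regularity for Legendrian mean curvature flow]{Unique continuation for the Reeb height and partial regularity of Legendrian mean curvature flow at the first singular time}
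\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the limit of a closed $n$-dimensional Legendrian mean curvature flow at its first singular time is a smooth Legendrian submanifold, with locally constant integer multiplicity, outside a closed set of Hausdorff dimension at most $n-1$. The bound is sharp. The ambient space is any compact $\eta$-Einstein Sasakian manifold, the mean curvature form is exact, and no assumption is made on multiplicities or on the rate of blow-up. Off the exceptional set the tangent flow is unique, and either the flow converges smoothly or its sheets approach one another at the rate $e^{-c/(T-t)}$. The proof rests on a logarithmic convexity inequality for the Reeb height over a centre manifold, which holds however the sheets are branched.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
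A theorem of Almgren \cite{Al} says that an area-minimising current of dimension $n$ is a smooth submanifold with locally constant multiplicity, off a closed set of dimension at most $n-2$. The difficult points are those where a tangent cone is a plane of multiplicity greater than one. This paper proves a theorem of the same kind for the limit of a Legendrian mean curvature flow at its first singular time.

Throughout, $(M^{2n+1},\eta,\xi,\Phi,g)$ is a compact $\eta$-Einstein Sasakian manifold with constant $K$, and $\Sigma$ is a closed $n$-manifold. We consider a smooth family of Legendrian immersions $F\colon\Sigma\times[0,T)\to M$, $T<\infty$, with a real function $\theta$, the Legendrian angle, such that
\begin{equation}\label{eq:flow}
H=\Phi\nabla\theta,\qquad \partial_tF=H-2\theta\xi,\qquad(\partial_t-\Delta)\theta=(K+2)\theta .
\end{equation}
This is the flow of Smoczyk \cite{Sm} for an initial immersion with exact mean curvature form, in the conventions of \cite{CQZ1}. We write $\Sigma_t=F_t(\Sigma)$. The \emph{final slice} $\Sigma_T$ is the compact set of limits of points of $\Sigma_{t_\nu}$ with $t_\nu\to T$.

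Chang, Qiu and Zhang \cite{CQZ1} found a monotonicity formula localised in the Reeb direction. They deduced that each tangent flow at a point $p\in\Sigma_T$ consists of finitely many stationary Lagrangian cones, placed at heights determined by their angles. We denote the total density of these cones by $\Theta(p)$. In \cite{CQZ2} they proved that the flow is smooth near $p$ when $\Theta(p)$ is close to one.

By the stratification of White \cite{Wh1}, off a set of dimension $n-1$ some tangent flow lies over a single plane, of multiplicity $\Theta(p)$. When $\Theta(p)\ge2$, these results do not describe $\Sigma_T$ near $p$. The sheets may be branched or folded over one another at scales tending to zero, and the height does not separate sheets with the same angle. For all that these results say, $\Sigma_T$ could fail to be smooth on a set of positive $n$-dimensional measure. We show that this does not happen.

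\subsection{Main results}
The regular points of the final slice are the following.

\begin{definition}\label{def:sheet}
A point $p\in\Sigma_T$ is a \emph{sheet point} if it has a neighbourhood $O$, with projection $\pi$ to a local leaf space of the Reeb foliation, such that:
\begin{enumerate}[(a)]
\item $\Sigma_T\cap O$ is a smooth embedded Legendrian $n$-manifold, on which $\Theta$ is a constant positive integer;
\item the area measures of $\Sigma_t$ converge on $O$ to $\Theta\,\cH^n\llcorner\Sigma_T$;
\item for some $c>0$ and all $t$ near $T$, the set $\pi(\Sigma_t\cap O)$ lies within distance $e^{-c/(T-t)}$ of a smooth embedded Lagrangian disc $D_t$. In every $C^l$ norm, $D_t$ is $O(T-t)$-close to a fixed disc containing $\pi(\Sigma_T\cap O)$.
\end{enumerate}
The set $\cR$ of sheet points is open in $\Sigma_T$. We put $\cS=\Sigma_T\setminus\cR$.
\end{definition}

\begin{mainthm}[Partial regularity of the final slice]\label{thm:A}
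For every $n\ge1$ and every flow \eqref{eq:flow}, the closed set $\cS$ has Hausdorff dimension at most $n-1$.
\end{mainthm}

The flow need not be embedded or almost calibrated. The bound is attained. Indeed, a suitable symmetric figure-eight lifts to a closed Legendrian curve which shrinks to a point \cite{DHW}. Its product with a flat Legendrian torus, in a compact Heisenberg quotient, has $\cS=\Sigma_T\cong T^{n-1}$.

\begin{mainthm}[Limit measure, tangent flows and curvature singularities]\label{thm:B}\leavevmode
\begin{enumerate}[(i)]
\item The area measures of $\Sigma_t$ converge on $M$ to $\Theta\,\cH^n\llcorner\cR$.
\item At every point of $\cR$ the weak contact tangent flow is unique, and lies over the tangent plane of $\Sigma_T$.
\item Suppose that the points with $\Theta=1$ are dense in $\Sigma_T$. Then the flow converges smoothly off $\cS$, so its curvature blows up on a set of dimension at most $n-1$.
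\end{enumerate}
\end{mainthm}

There is a Lagrangian version. Let $N$ be a compact Calabi--Yau manifold with integral K\"ahler class. A Lagrangian immersion into $N$ is \emph{rational} if a prequantum connection has finite holonomy along it.

\begin{mainthm}[Lagrangian flows]\label{thm:C}
Let $L_t$, $0\le t<T<\infty$, be a smooth mean curvature flow of closed, graded, rational Lagrangian immersions of dimension $n$ in $N$. Off a closed set of Hausdorff dimension at most $n-1$, its final slice is locally a finite union of smooth Lagrangian submanifolds.
\end{mainthm}

Theorem~\ref{thm:A} follows from Propositions~\ref{prop:collapse}, \ref{prop:order} and~\ref{prop:dimension}, and Theorems~\ref{thm:B} and~\ref{thm:C} are deduced from it in Section~\ref{sec:final}.

As in Almgren's theorem, regular points may have multiplicity greater than one. We do not exclude that several sheets collapse onto an open part of $\cR$, and we do not bound the curvature of $\Sigma_t$ there. This is the phenomenon of Tychonoff: a local solution of the heat equation can vanish identically at its final time, at the rate in Definition~\ref{def:sheet}(c). For closed plane curves the corresponding global question is settled in the recent preprint \cite{NH}.

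\subsection{Relation to the regularity theory}
The almost everywhere regularity theorem of Brakke \cite{Br}, and its form at the first singular time in \cite{Ec}, assume unit density almost everywhere. For embedded surfaces in $\R^3$ higher multiplicity is excluded by Bamler and Kleiner \cite{BK}, and for curves the final slice was described by Angenent \cite{An}. For Lagrangian and Legendrian flows, the refinements in \cite{LSS,LS,CQZ3} of the structure theory of Neves \cite{Ne} concern cones of multiplicity one. Ghosh \cite{Gh} obtains a uniqueness theorem with higher multiplicity for surfaces, under a bound on the mean curvature. We know of no earlier partial regularity theorem for the final slice in all dimensions without a hypothesis on the multiplicity.

Our plan is that of Almgren and of De Lellis and Spadaro \cite{DS}: subtract a centre manifold, and control the frequency of what is left. The use of exact solutions as approximations is taken from Brena, De Lellis and Franceschini \cite{BDF}. Logarithmic convexity goes back to Agmon and Nirenberg \cite{AN}, and the Gaussian frequency to Poon \cite{Po}. For a linear equation, the alternative of Section~\ref{sec:order} is the space-like strong unique continuation theorem of Alessandrini and Vessella \cite{AV} and Fern\'andez \cite{Fe}. Three features of the present problem need new arguments.

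\emph{There are no competitors.} The flow minimises nothing, so Almgren's approximation by multiple-valued graphs is not available. We take the frequency of the Reeb height, a smooth scalar function on $\Sigma_t$, instead of that of the normal displacement. Up to quadratic errors, its gradient is the displacement and its Laplacian is the angle. Both solve heat equations, so the computation takes place on $\Sigma_t$ and never involves the full second fundamental form.

\emph{The flow folds.} Sheets whose angles differ by a multiple of $\pi$ can be joined by an edge that moves with unbounded speed. The angle-corrected height of \cite[Section~6]{Ne} and \cite{CQZ1} keeps such edges out of the region in which we work.

\emph{The frequency is unbounded.} To reach a neighbourhood of fixed size, one must allow frequencies of order $(T-t)^{-1}$. We therefore work on a ball of large radius $R$ in parabolic units, correct the centre manifold at very short intervals, and lose only $O(R^{3/4})$ in radius from one scale to the next.

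\subsection{Relation to the contact blow-up analysis}
From \cite{CQZ1} we use the area ratio bound, the clearing-out lemma and the description of weak contact tangent flows. They are recalled in Section~\ref{subsec:local}. They reduce the problem to a single local leaf space, so the Reeb foliation may be irregular.

\subsection{Organisation}
Section~\ref{sec:setting} sets up the coordinates. Section~\ref{sec:models} treats a flow close to a graphical solution, and Section~\ref{sec:centre} constructs its centre. The convexity inequality is proved in Section~\ref{sec:convex} and iterated over scales in Section~\ref{sec:order}. Section~\ref{sec:final} contains the dimension estimate.

\section{Conventions, hypotheses and local geometry}\label{sec:setting}

We translate time so that the flow ends at $t=0$, and keep the notation $\Sigma_T$. By the maximum principle $|\theta|\le C_\theta$. Unless stated otherwise, the positive constants $C,c$ depend only on $M$ and the flow, and may change from line to line.

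\subsection{Darboux coordinates and the phase}
Cover $M$ by finitely many foliation charts with coordinates $(X,z)$, $X=(x,y)\in\R^n\times\R^n$, in which $-\frac12\eta=dz-y\cdot dx$. The transverse metric $g$ has K\"ahler form $dx\wedge dy$ and Einstein constant $k=K+2$. The projection of the flow is a Lagrangian mean curvature flow with the same induced metric and area measure $\mu_t$. With $\Box=\partial_t-\Delta$,
\begin{equation}\label{eq:local}
\nabla z=y_i\nabla x_i,\qquad\partial_tz=\theta+y\cdot\partial_tx,\qquad H=J\nabla\theta,\qquad\Box\theta=k\theta .
\end{equation}

Since the Ricci form is $k\,dx\wedge dy$, the transverse canonical bundle has a unit section $\Omega$ with $\nabla\Omega=-ik(y\cdot dx)\Omega$. Let $\vartheta(X,\Pi)\in\R/\pi\Z$ be its argument on a Lagrangian plane $\Pi$. Along a Legendrian immersion $d(\vartheta+kz)=\langle H,J\cdot\rangle$; see the computation in \cite[Section~2.5]{CQZ1}. The usual variation formula for the phase gives $\partial_t(\vartheta+kz)=\Delta\theta+k\theta$. Hence $\theta-\vartheta-kz$ is locally constant in space and time.

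A \emph{normalisation} of a portion of the flow is a locally constant real function $\mathsf c\equiv\theta-\vartheta-kz\pmod\pi$. Put
\[
b(t)=(e^{kt}-1)/k\qquad(b(t)=t\text{ if }k=0).
\]
Given a normalisation, we replace $(z,\theta)$ by $(z-\mathsf cb,\theta-\mathsf cb')$. This preserves \eqref{eq:local}. Since $b'-kb=1$, it gives
\begin{equation}\label{eq:phase}
\theta\equiv\vartheta+kz\pmod\pi .
\end{equation}

Let $G(x,y,S)$ be a real branch of $\vartheta$ on the graphs of symmetric matrices $S$. A \emph{reference} is a smooth solution of the parabolic equation
\begin{equation}\label{eq:graph}
u_t=G(x,Du,D^2u)+ku .
\end{equation}
Its graph $(y,z)=(Du,u)$, normally parametrised and with $\theta=u_t$, solves \eqref{eq:local} and \eqref{eq:phase}.

Fix for each $p\in\Sigma_T$ a chart containing it. \emph{Coordinates at $p$} are obtained by the contact lift of an affine symplectic map which moves $p$ to the origin and makes $g(p)$ Euclidean. They are unique up to $U(n)$. Coordinates \emph{of scale $i\in\mathbb N$} are then $(X/r,z/r^2,t/r^2)$ with $r=e^{-i/2}$, the metric being divided by $r^2$. In these changes we keep $\theta$ and $\vartheta+kz$ fixed. At scale $i$ we have $k=O(r^2)$, and all $X$-derivatives of $g$ and $\vartheta$ are $O(r)$.

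\subsection{The local flow}\label{subsec:local}
In our coordinates the results of \cite{CQZ1} that we need read as follows. The height used there is, in the rescaled limit, $-4(z-\frac12x\cdot y)$.
\begin{enumerate}
\item[(D)] \cite[Section~2.4]{CQZ1} In a chart, the part of $\Sigma_t$ over a ball of radius $s$ in the leaf space has area at most $Cs^n$.
\item[(L)] \cite[Theorem~A(iii)]{CQZ1} If $p'\in\Sigma_t$ and $s$ is small, then $\Sigma_{t-s^2}$ has area at least $cs^n$ in the box $\{|X|\le Cs,\ |z|\le Cs^2\}$ centred at $p'$.
\item[(T)] \cite[Theorem~B]{CQZ1} Every sequence of rescalings at $p$ with $r\to0$ has a subsequence along which $(X,z,\theta)_\#\mu_t$ converges for all $t<0$. The limit is a finite sum of stationary integral Lagrangian cones $\cC_j$, independent of $t$, with $\theta=\bar\theta_j$ and $z-\frac12x\cdot y=t\bar\theta_j$ on $\cC_j$. The numbers $\bar\theta_j$ and the vertex densities of the $\cC_j$ depend only on $p$.
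\end{enumerate}

\begin{lemma}\label{lem:box}
Let $C_1=C_\theta+1$. For $p\in\Sigma_T$ there is $r_p\in(0,1)$ such that, in coordinates at $p$, every point of the flow with $|X|\le r_p$, $|t|\le r_p^2$ and $|z|\le4C_1r_p^2$ satisfies
\[
|z|\le C_1(|X|^2+|t|).
\]
\end{lemma}
\begin{proof}
Otherwise there are points of the flow which tend to $(p,0)$ and violate the inequality. Rescale so that $|z|=1$ at these points, and pass to a limit. The limit point has $C_1(|X|^2+|t|)\le1$. By (L) and (T) it also has $|z-\frac12x\cdot y|\le C_\theta|t|$. These inequalities are incompatible with $|z|=1$.
\end{proof}

The part of the flow in the interior of this box is the \emph{local flow} at $p$. It avoids the top and the bottom, so its projection is a properly immersed mean curvature flow in $\{|X|<r_p\}$. The tangent flows of the projection are the static cones $\cC=\sum_j\cC_j$, and its Gaussian density is $\Theta(p)$. We call $p$ \emph{flat} if one such cone is a multiple of a plane.

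Fix a radial cut-off $\psi_0\ge0$ which is positive exactly on $\{|X|<\frac12\}$. For the local flow at scale $i$ put
\[
e_p(i)=\inf_\Pi\int\psi_0\,\dist(X,\Pi)^2\,d\mu_{-1},
\]
the infimum being over Lagrangian subspaces. By (T) and the constancy theorem,
\begin{equation}\label{eq:slow}
e_p(i+1)-e_p(i)\to0,\qquad\text{and $p$ is flat if and only if }\liminf_ie_p(i)=0 .
\end{equation}

\subsection{Standard estimates}
Put $\Box^*=\partial_t+\Delta-|H|^2$. For functions $\phi,\psi$ on the flow, with $\psi$ compactly supported in space,
\begin{equation}\label{eq:green}
\frac d{dt}\int\phi\psi\,d\mu_t=\int(\psi\,\Box\phi+\phi\,\Box^*\psi)\,d\mu_t .
\end{equation}
For an ambient cut-off $\psi$, the term $-|H|^2\psi^2$ absorbs the term linear in $H$. So $\Box^*\psi^2$ is bounded above in terms of the derivatives of $\psi$, and the usual energy inequalities hold.

We also use the mean value inequality \cite[Proposition~4.25]{Ec} in its standard $L^1$ form. If $\phi\ge0$ and $\Box\phi\le C\phi$, then $\phi$ at a point is at most $Cs^{-n-2}$ times its integral over the backward parabolic cylinder of radius $s\le1$. For \eqref{eq:graph} and its linearisations we use the maximum principle and the Schauder theory of \cite{Li}.

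\section{Flows close to a graphical solution}\label{sec:models}

We fix a small constant $\varepsilon_0$ and then a large constant $R_*$, subject to finitely many conditions which appear below. Balls $B_s(x)$ and $B_s=B_s(0)$ lie in the $x$-space, and
\[
Q_s(x,t)=B_s(x)\times[t-s,t].
\]
For functions on the flow, integrals and suprema over such a set refer to the part of the flow above it.

\subsection{The relative equations}
Work at $p$ at scale $i$. Let $u$ be a reference on $B_R\times[t_0,0]$, $t_0\ge-3$, with
\begin{equation}\label{eq:kappa}
\begin{gathered}
|D^3u|+|D^4u|\le\kappa,\qquad|Du(0,0)|+|D^2u(0,0)|\le\kappa,\\
\kappa\ge\max\{r/r_p,\,e^{-R/2}\},\qquad\kappa R\le\varepsilon_0,\qquad R\ge R_* .
\end{gathered}
\end{equation}
By \eqref{eq:graph}, $|Du_t|+|D^2u_t|\le C\kappa$ and $|D^2u|\le C\kappa R$. The estimates of this section remain true if the first line of \eqref{eq:kappa} holds with $C\kappa$. On the normalised flow put
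\begin{gather*}
f=z-u,\qquad Y=y-Du,\qquad\sigma=\theta-u_t,\qquad\beta=|\nabla Y|,\\
q=|f|+|Y|+|\sigma|,\qquad\bq=q+\beta+|\nabla\sigma|,\qquad A^{ij}=\langle\nabla x_i,\nabla x_j\rangle,\qquad B_{ij}=\langle\nabla Y_i,\nabla x_j\rangle .
\end{gather*}
The tilt $\beta$ is bounded, but need not be small. Let $a^{ij}(x,t)$ be the value of $A^{ij}$ on the graph of $u$. Then $|a-I|\le C\kappa R$ and $|Da|+|D^2a|+|a_t|\le C\kappa$.

The letter $\gamma$ stands for any coefficient of size $O(\kappa)$ which is a smooth function of $x$, $Du$, $D^2u$ and $D^3u$. In particular it depends only on $(x,t)$.

\begin{lemma}\label{lem:equations}
Where $|Y|\le2$, the following hold.
\begin{enumerate}[(a)]
\item $\Box Y$ and $\Box\sigma-k\sigma$ are $O(\kappa(|Y|+\beta))$. In particular $\Box|Y|^2\le-\beta^2+C|Y|^2$.
\item $\nabla f=Y_i\nabla x_i$, $\ \Delta f=\tr B+Y\cdot\Delta x$, and $\Box f=\sigma-\tr B+Y\cdot\Box x$.
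\item $\sigma-kf\equiv\tr B+\gamma\cdot Y+O(|Y|^2+\beta^2)\pmod\pi$.
\item $A=a+O(|Y|+\beta)$, $\ \Box x=\gamma+O(\kappa(|Y|+\beta))$, and $\Delta x=\gamma+O(\bq)$. For $\psi=\psi(x,t)$, with $|\psi|_2=|\psi|+|D\psi|+|D^2\psi|$,
\[
\Box^*\psi=\psi_t+a^{ij}\psi_{ij}+\gamma\cdot D\psi+\gamma\psi+O\big((\bq+\bq^2)|\psi|_2\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be the tangent plane. The distance from $(y,\Pi)$ to $(Du,\operatorname{graph}D^2u)$ is comparable to $|Y|+\beta$. The function $\Box X$ is minus the trace over $\Pi$ of the Hessian of the coordinates. It is a smooth function of $(X,\Pi)$ which is $O(\kappa)$ with its derivatives. Moreover
\[
\Box\psi=\psi_t+\psi_i\,\Box x_i-A^{ij}\psi_{ij}.
\]
Hence $\Box Y$ and $\Box\sigma-k\sigma$ are functions of $(X,\Pi,t)$ with Lipschitz constant $C\kappa$ in $(y,\Pi)$. They vanish on the graph of $u$, since that graph is a solution. This proves (a). Part (d) follows in the same way, using $H=J\nabla u_t+J\nabla\sigma$. Part (b) follows from \eqref{eq:local}.

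For (c) we may assume that $\beta$ is small. Then $\Pi$ is the graph of $D^2u+S$ with $|S|\le C\beta$, and $\tr B=A^{ij}S_{ij}$. The derivative of the phase in the direction $S$ is $a^{ij}S_{ij}$. Now subtract \eqref{eq:graph} from \eqref{eq:phase} and expand.
\end{proof}

Where $q$ is small, (c) is an equality. For small $\beta$ the multiple of $\pi$ must vanish, and otherwise it is covered by $O(\beta^2)$. There we obtain
\begin{equation}\label{eq:f}
\begin{gathered}
\Box f=kf+\gamma\cdot Y+O(|Y|^2+\beta^2),\qquad\Delta f=\sigma-kf+\gamma\cdot Y+O(\bq^2),\\
|\sigma|\le C(\kappa|f|+|Y|+\beta).
\end{gathered}
\end{equation}

\subsection{Interior estimates and folds}
In this subsection ``the flow'' means its part with $|Y|<1$, except in Lemma~\ref{lem:folds}(a). We write
\[
\omega=e^{-cR^3},
\]
with the usual convention on $c$. This error is far smaller than all the Gaussian weights used below.

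\begin{lemma}\label{lem:interior}
If $R^{-40}\le s\le1$ and $q\le Ce^{-R/2}$ on $Q_{2s}$, then
\[
\sup_{Q_s}q^2+\iint_{Q_s}\bq^2\le R^C\iint_{Q_{2s}}f^2+\omega .
\]
\end{lemma}
\begin{proof}
Let $\psi(x,t)$ be a cut-off vanishing on the parabolic boundary, with derivatives at most $R^C$. Since $A\ge\frac34-C\beta^2$, \eqref{eq:f} gives $\Box f^2\le-|Y|^2+C|Y|^2\beta^2+C|f|(|f|+\beta)$. The energy inequalities for $|Y|^2$ and $f^2$ are therefore
\[
\iint\psi^4\beta^2\le R^C\iint\psi^2|Y|^2,\qquad
\iint\psi^2|Y|^2\le R^C\iint_{\spt\psi}f^2+C\iint\psi^2\big(|f|\beta+e^{-R}\beta^2\big).
\]
By Young's inequality,
\[
\iint\psi^4(\beta^2+|Y|^2)\le R^C\iint_{\spt\psi}f^2+R^Ce^{-R}\iint_{\spt\psi}\beta^2 .
\]
Iterating over $\lceil R^2\rceil$ nested boxes bounds $\iint_{Q_{3s/2}}(\beta^2+|Y|^2)$ as required. By \eqref{eq:f} the same bound holds for $\sigma^2$. Finally, $\phi=|Y|^2+c(f^2+\sigma^2)$ satisfies $\Box\phi\le-c(\beta^2+|\nabla\sigma|^2)+C\phi$. Apply the mean value and energy inequalities to $\phi$.
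\end{proof}

The angle-corrected height relative to $u$ is
\[
v=f-\tfrac12x\cdot Y-(b/b')\,\sigma .
\]
It does not depend on the normalisation.

\begin{lemma}\label{lem:folds}\leavevmode
\begin{enumerate}[(a)]
\item Where $|Y|\le2$, the function $\Psi=|Y|^2+cv^2$ satisfies $\Box\Psi\le C\Psi$.
\item Let $-2\le t_0\le-e^{-3}$, $S\le R-1$ and $\delta\le e^{-R}$. Suppose that $|Y|+|v|\le\delta$ over $B_{S+1}\times[t_0,0)$. Then over $B_S\times[t_0/2,-e^{-20}]$ there is a normalisation in which $q\le CR\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(a).} By Lemma~\ref{lem:equations}, up to terms $O(|Y|+\beta)$,
\[
\Box f=\sigma-\tr B,\qquad\Box(x\cdot Y)=-2\tr B,\qquad\Box\big((b/b')\sigma\big)=\sigma .
\]
For the last identity we used $(b/b')'+kb/b'=1$. So $\Box v=O(|Y|+\beta)$, which gives (a).

\emph{(b).} Start with any normalisation, and put $\phi=f/b$ for $t\le-e^{-20}$. The hypothesis gives $\sigma=b'\phi+O(R\delta)$. Hence
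\[
\Box\phi=O(\beta+R\delta),\qquad|\nabla\phi|\le C\delta,\qquad\sigma-kf=\phi+O(R\delta).
\]
By the first two relations, $\Psi_1=|Y|^2+c\sin^2\phi+R^2\delta^2$ satisfies $\Box\Psi_1\le C\Psi_1$. By the third and Lemma~\ref{lem:equations}(c), $|\sin\phi|\le C(\beta+R\delta)$. The energy inequality bounds the local integrals of $\beta^2$ by $C\delta^2$. The mean value inequality now gives $|\sin\phi|\le CR\delta$. So the multiple of $\pi$ nearest to $\phi$ is locally constant, and we add it to the normalisation.
\end{proof}

\subsection{Models}
\begin{definition}\label{def:model}
A \emph{model} at $p$, of scale $i$, radius $R$ and bound $\kappa$, consists of coordinates of scale $i$ and a reference $u$ on $B_R\times[-1,0]$ with \eqref{eq:kappa} and $D^2u(0,0)=0$. Its \emph{piece} is the part of the local flow with $|x|<R$ and $|Y|<1$. On the piece we require
\[
|Y|\le e^{-R}\quad\text{for }-1\le t<0,\qquad q\le e^{-R}\quad\text{for }-1\le t\le-e^{-16},
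\]
the latter in some normalisation.
\end{definition}

The piece is proper over $B_R$ and contains all points of the flow near $(p,0)$. Subtracting a multiple of $\pi b$ from both $z$ and $u$ changes nothing. Since $\sigma$ is small and $u_t$ has bounded oscillation, we may and do assume $|\mathsf c|\le C$. Then $u_t=O(1)$, and $z,u,v=O(R^2)$ by Lemma~\ref{lem:box}.

\begin{lemma}\label{lem:degree}
For each model there is an integer $\mathsf Q\ge1$ such that, for $t\in[-1,-e^{-16}]$ and $\psi\in C_c(B_R)$,
\[
\int\psi\,d\mu_t=\mathsf Q\int\psi\,d\mathrm{vol}_u+O\Big(\int|\psi|(q+\beta)\,d\mu_t\Big).
\]
Here $d\mathrm{vol}_u$ is the volume form of the graph of $u$. At these times the piece projects onto $B_R$.
\end{lemma}
\begin{proof}
Orient the piece and the graph by $e^{-i(\theta-kz)}\Omega$, which is real by \eqref{eq:phase}. Let $\mathsf Q$ be the degree of the projection, which does not depend on $t$. The pull-back of $d\mathrm{vol}_u$ is $(1+O(q+\beta))\,d\mu_t$, because for small $\beta$ the oriented tangent planes are close. This gives the formula. The piece reaches $p$, so by Huisken's monotonicity formula and (D) it has area at least $c$ over $B_C$. The local space-time integrals of $\beta^2$ are $O(e^{-2R})$. Hence $\mathsf Q\ge1$, and the projection is onto.
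\end{proof}

Together with (D), this shows that the area over $B_s(x)$ is comparable to $s^n$ when $e^{-R}\le s\le1$.

\begin{lemma}\label{lem:start}
Suppose that $e_p(i)\to0$ along a sequence of scales $i\to\infty$, and let $\bar R\ge R_*$. At all late scales of the sequence, and for every $R\in[R_*,\bar R]$, there is a model of radius $R$ with $\kappa=e^{-R/2}$.
\end{lemma}
\begin{proof}
It suffices to treat a subsequence which converges to a multiple of a plane, and we take this plane to be $\{y=0\}$. Cut off the $X$-dependence of \eqref{eq:graph} outside a large ball. The equation then tends smoothly to the flat one. So it has solutions on $B_{2\bar R}\times[-3,0]$ which tend smoothly to $\vartheta_0t$, where $\vartheta_0$ is the phase of the plane. A rotation tending to the identity makes $D^2u(0,0)=0$.

By (T) and Lemma~\ref{lem:box}, the local space-time integrals of $\Psi$ tend to zero. By Lemma~\ref{lem:folds}(a) and the mean value inequality, $\Psi\to0$ uniformly on $\{|x|\le\bar R+1,\ |Y|<1,\ -2\le t<0\}$. Apply Lemma~\ref{lem:folds}(b).
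\end{proof}

\section{The centre of a model}\label{sec:centre}

The distance from the flow to a reference can be much larger than the distance between its sheets. In this section we correct the reference so that the average of the sheets is negligible. We then show that the result is essentially independent of the model.

\subsection{The construction}
Fix a model, and put
\[
h=R^{-30},\qquad\ell=e^{-R/20},\qquad t_m=-\tfrac34+mh .
\]
On $B_{R-1}\times[-\frac34,0]$ all derivatives of $D^2u$ are bounded, by interior estimates. The function $u+w$ is a reference if
\[
w_t=G(x,Du+Dw,D^2u+D^2w)-G(x,Du,D^2u)+kw .
\]
We extend this equation from $B_{R-2}$ to $\R^n$. To do so, compose its coefficients with a map $\R^n\to B_{R-1}$ which has bounded derivatives and is the identity on $B_{R-2}$.

Data which are small in $C^7$ then have a solution up to $t=0$, whose $C^6$ norm is at most $C$ times the $C^7$ norm of the data. The difference of two such solutions solves a linear uniformly parabolic equation with coefficients bounded in $C^4$. By Gaussian decay, in a time $2h$ the data at distance more than $R^{-13}$ have influence $O(e^{-cR^4})$.

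Let $(\phi_\nu)$ be a standard partition of unity of mesh $\ell$. Let $0\le\chi_0\le1$ be a cut-off which equals $1$ on $B_{R-2}$ and is supported in $B_{R-1}$. Put $u_0=u$. For $m\ge1$ with $t_m\le-e^{-16}$, let $u_m$ be the solution on $[t_m,0]$ with
\begin{equation}\label{eq:update}
u_m=u_{m-1}+\chi_0\sum_\nu c_\nu\phi_\nu\quad\text{at }t=t_m,\qquad
c_\nu=\frac{\int(z-u_{m-1})\phi_\nu\,d\mu_{t_m}}{\int\phi_\nu\,d\mu_{t_m}} .
\end{equation}
The \emph{centre} of the model is
\[
U=u_m\quad\text{for }t_{m+1}\le t<t_{m+2}.
\]
From now on $f,Y,\sigma,q,\bq,a$ refer to $U$, and a subscript $m$ refers to $u_m$. For $|x|\le R-3$ and $-\frac12\le t\le-e^{-16}$ put
\[
[f](x,t)=\sup_{Q_{R^{-12}}(x,t)}|f|+\omega,\qquad
\loc f(x,t)=\Big(\iint_{Q_{R^{-9}}(x,t)}f^2\Big)^{1/2}+\omega .
\]

Two elementary facts will be used. First, iteration shows that for functions $0\le\phi\le1$ and $\phi'\ge0$ of $(x,t)$,
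\begin{equation}\label{eq:absorb}
\phi\le\phi'+e^{-cR}\sup_{Q_{CR^{-12}}}\phi\quad\text{implies}\quad\phi\le2\sup_{Q_{CR^{-10}}}\phi'+\omega .
\end{equation}
Second, two references with the same averages are close.

\begin{lemma}\label{lem:weak}
Let $R^{-100}\le s\le1$. Let $w$ be the difference of two references on $Q_s(x,t)$ whose Hessians are small and bounded in $C^4$. Suppose that $|w|\le\mathsf m$ there, and that
\[
\Big|\int w\psi\,d\mu_t\Big|\le e^{-c_1R}\,\mathsf m\,\|\psi\|_{C^3}\qquad\text{for }\psi\in C_c^\infty(B_s(x)).
\]
Then $|w|_2+|w_t|\le e^{-cR}\mathsf m$ at $(x,t)$, with $c$ depending on $c_1$.
\end{lemma}
\begin{proof}
By the interior estimates for the linear equation of $w$, its derivatives up to order four are at most $R^C\mathsf m$ on $Q_{s/2}$. Test with a non-negative bump of radius $\ell'=e^{-c_2R}$ about a point of $B_{s/4}(x)$. By the area bounds, at that point
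\[
|w|\le C\big(R^C\ell'+e^{-c_1R}\ell'^{\,-n-3}\big)\mathsf m .
\]
Choose $c_2$ small. Interpolation then bounds $|w|_2$, and the equation bounds $w_t$.
\end{proof}

\begin{proposition}\label{prop:centre}
The functions $u_m$ exist, and the following hold.
\begin{enumerate}[(a)]
\item $|u_m-u|\le Ce^{-R}$ and $\|u_m-u\|_{C^6}\le e^{-R/2}$ on $[t_m,0]$.
\item $\displaystyle\sup_{Q_{CR^{-10}}}q^2+\iint_{Q_h}\bq^2\le R^C\loc f^2$.
\item The jumps of $U$, $DU$, $D^2U$ and $U_t$ at the times $t_m$ are at most $e^{-cR}\loc f$.
\item $|\int f\psi\,d\mu_t|\le e^{-cR}\,[f](x,t)\,\|\psi\|_{C^3}$ for $\psi\in C^\infty_c(B_h(x))$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{(a).} Put $w_m=u_m-u$. Let $\mathsf s_m$ be the larger of $e^{-R}$ and the supremum of $|w_m|$ on $[t_m,t_{m+1}]$. At time $t_m$, the function $w_m$ is a convex combination of $w_{m-1}$ and of averages of $z-u$, up to an error $C\ell\sup|Dw_{m-1}|\le C\ell h^{-1/2}\mathsf s_{m-1}$. The maximum principle gives $\mathsf s_m\le(1+Ch)\mathsf s_{m-1}$, so $\mathsf s_m\le Ce^{-R}$.

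By parabolic smoothing $\|w_{m-1}(t_m)\|_{C^7}\le R^Ce^{-R}$. Hence $\|w_m(t_m)\|_{C^7}\le C\ell^{-7}e^{-R}$. So the induction continues and (a) holds. In particular $[f]\le Ce^{-R}$, and Lemma~\ref{lem:interior} applies to every $u_m$.

\emph{Local bounds.} Let $t\in[t_m,t_{m+2}]$, and evaluate $[f]$ at $(x,t)$. We work within distance $CR^{-13}$ of $x$ and up to time $t$. The corrections \eqref{eq:update} at $t_{m-1}$ and $t_m$ are averages of $f$. By the maximum principle, Gaussian decay and the Schauder estimates,
\[
|u_{m-1}-u_{m-2}|+|u_m-u_{m-1}|\le C[f],\qquad\|u_m-u_{m-1}\|_{C^3}\le C\ell^{-4}[f],
\]
each term on its time interval. Consequently
\begin{equation}\label{eq:fm}
|f_{m-1}|\le C[f]\ \text{ on }[t_{m-1},t],\qquad|f_m|\le C[f]\ \text{ on }[t_m,t].
\end{equation}
Apply Lemma~\ref{lem:interior} to $u_{m-1}$, and use $\bq_m\le C\bq_{m-1}+C\|u_m-u_{m-1}\|_{C^3}$. This gives
\begin{equation}\label{eq:quadratic}
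\int_{t_m}^t\!\int\bq_m^2\le R^C\ell^{-8}[f]^2\le e^{-R/2}[f].
\end{equation}

\emph{(d).} Insert \eqref{eq:f} and Lemma~\ref{lem:equations}(d) into \eqref{eq:green}. In the term $\gamma\cdot Y_m$ substitute $a^{ij}(Y_m)_i=\langle\nabla f_m,\nabla x_j\rangle+O(\bq_m^2)$, and integrate by parts. We obtain
\[
\frac d{dt}\int f_m\psi\,d\mu_t=\int f_m\,\mathcal P\psi\,d\mu_t+O\Big(\int\bq_m^2|\psi|_2\,d\mu_t\Big).
\]
Here $\mathcal P=\partial_t+a_m^{ij}\partial_{ij}+\cdots$ is a linear operator whose coefficients are functions of $(x,t)$ with bounded H\"older norms.

Extend the coefficients to $\R^n$, and solve $\mathcal P\psi=0$ backwards from $t$ to $t_m$, starting from the given test function. The solution has $|\psi|_2\le C\|\psi(t)\|_{C^3}$. It can be cut off at distance $R^{-13}$ from $x$, with a relative error $O(e^{-cR^4})$. At time $t_m$, choosing $x_\nu\in\spt\phi_\nu$,
\[
\int f_m\psi\,d\mu=\sum_\nu\int\big(\psi-\psi(x_\nu)\big)\phi_\nu\,(f_{m-1}-c_\nu)\,d\mu=O\big(\ell\,[f]\sup|D\psi|\big).
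\]
With \eqref{eq:quadratic} this proves the inequality of (d) for $f_m$ on the whole interval $[t_m,t_{m+2}]$.

\emph{(b), (c).} Let $t\in[t_m+h/2,t_{m+1}]$. The last inequality holds for both $f_m$ and $f_{m-1}$, so Lemma~\ref{lem:weak} gives
\begin{equation}\label{eq:jump}
|u_m-u_{m-1}|_2+|\partial_t(u_m-u_{m-1})|\le e^{-cR}[f].
\end{equation}
Now let $t\in[t_{m+1},t_{m+2})$. By \eqref{eq:jump}, $f_m$ and $f$ differ on $Q_{h/2}(x,t)$ by at most $e^{-cR}\sup_{Q_{2R^{-12}}}|f|+\omega$. Lemma~\ref{lem:interior} gives, above $(x,t)$,
\[
|f|\le R^C\Big(\iint_{Q_h}f^2\Big)^{1/2}+e^{-cR}\sup_{Q_{2R^{-12}}}|f|+\omega .
\]
By \eqref{eq:absorb}, $\sup_{Q_{CR^{-10}}}[f]\le R^C\loc f$. Then (c) follows from \eqref{eq:jump}, and (b) from \eqref{eq:fm} and Lemma~\ref{lem:interior}.
\end{proof}

\subsection{Comparison of centres}
Consider two models, possibly at different points, whose scales $i$ differ by at most four. Rescale them to a common scale. Suppose that their coordinates then differ by the lift of an affine map whose linear part is within a small distance $\epsilon$ of the identity. Suppose also that their pieces coincide in the region considered.

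The two normalisations differ by a constant multiple of $\pi$, since both angles $\sigma$ are small. We absorb this constant into the second reference. Write the second centre as a graph $U'$ in the first coordinates. This changes its quantities $f',Y',\sigma'$ by
\begin{equation}\label{eq:change}
O(|Y'|^2),\qquad O(\epsilon|Y'|),\qquad O(\epsilon|Y'|)
\end{equation}
respectively. For the first estimate, note that both versions of $f'$ vanish on the Legendrian graph and have the contact form as their differential there, and that their difference is independent of $z$.

\begin{lemma}\label{lem:compare}
Let $R\le R'$ be the two radii. Where both centres are defined,
\[
|U-U'|_2+|\partial_t(U-U')|\le e^{-cR}\min\{\loc f,\loc{f'}\}+\omega,
\]
both local norms being formed with the radius $R$. If $R'\ge R^3$, then $|f|\le\omega$.
\end{lemma}
\begin{proof}
Suppose first that $R'<R^3$. On the flow, the second $x$-coordinate is a smooth function of $(x,t)$, up to $O(|Y'|)=O(e^{-R/2})$. Also $|Y'|^2\le e^{-cR}[f']$, by \eqref{eq:fm} and Lemma~\ref{lem:interior}. So \eqref{eq:fm} and Proposition~\ref{prop:centre}(d) remain true for $U'$ in the first coordinates.

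Apply Lemma~\ref{lem:weak} to the two references in use at time $t$. Their difference is bounded by \eqref{eq:fm}, because the piece projects onto the ball. We get
\[
|U-U'|_2+|\partial_t(U-U')|\le e^{-cR}\sup_{Q_{CR^{-12}}}(|f|+|f'|)+\omega .
\]
Since $|f-f'|=|U-U'|$, \eqref{eq:absorb} removes either $f$ or $f'$ from the right-hand side. Proposition~\ref{prop:centre}(b) then gives the assertion.

If $R'\ge R^3$, the second reference and its centre both have $q\le\omega$. Use that reference in place of $U'$, for which the bound on the averages is trivial. The same argument gives $q\le\omega$ for $U$, and both assertions follow.
\end{proof}

\section{Logarithmic convexity of the height}\label{sec:convex}

Fix a model, and let $\tau=-\log|t|$ range over $[1,16]$. Let $\chi(x)$ be a cut-off which equals $1$ on $B_{R-5}$ and is supported in $B_{R-4}$. Put
\[
\rho=|t|^{-n/2}e^{-|x|^2/(4|t|)},\qquad\langle\phi,\psi\rangle=\int\phi\psi\,\chi\rho\,d\mu_t,\qquad\|\phi\|^2=\langle\phi,\phi\rangle .
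\]
The \emph{height excess} $\cE$ and its \emph{depth} $\lambda$ are
\[
\cE(\tau)=\max\Big\{e^{-\Lambda(\tau)},\ \sup_{\tau-R^{-7}\le\tau'\le\tau}e^{2\tau'}\|f\|^2(\tau')\Big\},\qquad\lambda=-\log\cE,\qquad\Lambda(\tau)=\tfrac14(R-5)^2e^\tau .
\]
Thus $0\le\lambda\le\Lambda$, and $e^{-\Lambda}$ is the size of the weight at the cut-off. The quantity $e^{2\tau}\|f\|^2$ is scale invariant. Our errors will be measured by
\[
\zeta=\kappa R^3+R^{-3}.
\]

\subsection{The evolution identities}
A signed measure $\fn$ in $\tau$ is \emph{negligible} if $|\fn|([\tau-h,\tau])\le e^{-cR}\cE(\tau)$ for all $\tau$. The weight $\rho$ varies by a bounded factor on each box $Q_{R^{-9}}$, and $q\le Ce^{-R/2}$. So by Proposition~\ref{prop:centre} the following are negligible:
\begin{itemize}
\item cubic terms, bounded by $R^C\int q\,\bq^2\chi\rho\,d\mu_t$;
\item cut-off terms, bounded by $R^C\int_{\spt D\chi}\bq^2\rho\,d\mu_t$;
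\item the jumps at the times $t_m$ of the quadratic expressions below.
\end{itemize}
We write $\fn$ for any negligible measure, and a prime for the distributional derivative in $\tau$. Define
\[
V=\frac{(a^{ij}-\delta_{ij})x_ix_j}{4t^2},\qquad W=|t|\sigma-\tfrac12a^{ij}x_iY_j+\tfrac12|t|Vf .
\]
The function $W$ plays the role of the drift Laplacian of $f$, but contains no derivatives along the flow.

\begin{lemma}\label{lem:evolution}
Let $E$ stand for any function with $|E|\le C\kappa(|Y|+R|f|)$. Then
\begin{align}
(\|f\|^2)'&=2\langle f,W\rangle+\langle E,f\rangle+\fn,\label{eq:E1}\\
\langle f,W\rangle'&=2\|W\|^2+\langle E,W\rangle+O(\kappa R)\|f\|\big(\|\beta\|+R\|Y\|+R^2\|f\|\big)+\fn,\label{eq:E2}\\
(\|Y\|^2)'&\le-c\|\beta\|^2+C(1+\kappa R^3)\|Y\|^2+\fn,\label{eq:E3}\\
c\|Y\|^2&\le-\langle f,W\rangle+C(1+\kappa R^3)\|f\|^2+\fn,\label{eq:E4}\\
\|xf\|^2&\le C(\|Y\|^2+\|f\|^2)+\fn .\label{eq:E5}
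\end{align}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:equations}(d) and \eqref{eq:f},
\begin{gather*}
\Box^*\rho=\big(V+O(\kappa R)+O(R^2(\bq+\bq^2))\big)\rho,\qquad\Box f=E+O(\bq^2),\\
\rho^{-1}\operatorname{div}(\rho\nabla f)+\tfrac12Vf=W/|t|+E+O(R\bq^2).
\end{gather*}
Since $V=O(\kappa R^3)$, the first formula, \eqref{eq:green} and Lemma~\ref{lem:equations}(a) give \eqref{eq:E3}. Pairing the last formula with $f$ gives \eqref{eq:E4}. Integrating the divergence of $f^2\chi\rho\,x_i\nabla x_i$ gives \eqref{eq:E5}, because $a\ge\frac12$.

Let $\phi$ be $f$ or $W$. Apply \eqref{eq:green} to $f\phi$, and in the term $-2\langle\nabla f,\nabla\phi\rangle$ move the derivative onto $f$. The three formulas give
\[
\langle f,\phi\rangle'=2\langle W,\phi\rangle+\langle E,\phi\rangle+|t|\langle f,\Box\phi\rangle+\fn .
\]
For $\phi=f$ this is \eqref{eq:E1}. For $\phi=W$, Lemma~\ref{lem:equations} and \eqref{eq:f} give
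\begin{align*}
\Box(|t|\sigma)&=-\sigma+O(\kappa)(|f|+|Y|+\beta),\\
\Box\big(-\tfrac12a^{ij}x_iY_j\big)&=\tr B+O(\kappa R)(|Y|+\beta),\\
\Box(|t|Vf)&=O(\kappa R^2)(|Y|+R|f|)+O(R^2\bq^2).
\end{align*}
The leading terms cancel, since $\sigma-\tr B=E+O(\bq^2)$. This proves \eqref{eq:E2}.
\end{proof}

By \eqref{eq:E1} and \eqref{eq:E4}, $(\|f\|^2)'\le C(1+\kappa R^3)\|f\|^2+\fn$. Multiply by $e^{-C(1+\kappa R^3)\tau}$, integrate, and absorb $\fn$ into the weighted supremum of $\cE$. This gives
\begin{equation}\label{eq:growth}
\lambda(\tau_2)\ge\lambda(\tau_1)-C(1+\kappa R^3)\qquad(\tau_1\le\tau_2).
\end{equation}

\subsection{The convexity inequality}
\begin{proposition}\label{prop:convex}
There is a constant $C_2$ with the following property. Let $\varphi$ be a smooth function on $[\tau_1,\tau_2]\subset[1,16]$ with
\[
|\varphi'|\le100R^2,\qquad\varphi''\ge C_2\kappa R^3,\qquad\varphi\le\Lambda .
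\]
If $\varphi\le\lambda$ at $\tau_1$ and at $\tau_2$, then $\varphi\le\lambda+C(\kappa R+R^{-5})$ on $[\tau_1,\tau_2]$.
\end{proposition}
\begin{proof}
For a large constant $C_3$ put
\[
Z=W+\big(1+\tfrac12\varphi'\big)f,\qquad I=e^{\varphi+2\tau}\|f\|^2,\qquad P=e^{\varphi+2\tau}\Big(\langle f,Z\rangle-C_3\frac\kappa R\|Y\|^2\Big).
\]
In $P'$, the main terms of \eqref{eq:E1} and \eqref{eq:E2} add up to $e^{\varphi+2\tau}(2\|Z\|^2+\frac12\varphi''\|f\|^2)$. By Young's inequality their error terms are at most $e^{\varphi+2\tau}$ times
\[
\tfrac12\|Z\|^2+C\frac\kappa R\|\beta\|^2+C\kappa R\|Y\|^2+C\kappa R^3\|f\|^2+\fn .
\]
For large $C_3$, \eqref{eq:E3} absorbs the term with $\beta$, at the cost of another multiple of $\kappa R\|Y\|^2$. By \eqref{eq:E4},
\begin{equation}\label{eq:Y}
\|Y\|^2\le C|\langle f,Z\rangle|+CR^2\|f\|^2+\fn .
\end{equation}
Therefore
\begin{equation}\label{eq:P}
P'\ge e^{\varphi+2\tau}\|Z\|^2+\big(\tfrac12\varphi''-C\kappa R^3\big)I+e^\varphi\fn .
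\end{equation}
Likewise \eqref{eq:E1} and \eqref{eq:Y} give $I'=2P+O(\kappa)|P|+O(\kappa R)I+e^\varphi\fn$. With an integrating factor this becomes
\begin{equation}\label{eq:I}
\tilde I'=\mathsf p\,P+e^\varphi\fn,\qquad\tilde I=e^{O(\kappa R)}I,\qquad1\le\mathsf p(\tau)\le3 .
\end{equation}
So far only the bound on $\varphi'$ has been used.

Let $\mathsf m=\sup_{[\tau_1,\tau_2]}e^\varphi\cE$. The measures $e^\varphi\fn$ have total variation at most $e^{-cR}\mathsf m$. For large $C_2$, \eqref{eq:P} shows that $P$ is non-decreasing up to this error.

Fix $\tau$. If $P(\tau)\ge0$, then \eqref{eq:I} gives $\tilde I(\tau)\le\tilde I(\tau_2)+e^{-cR}\mathsf m$. If $P(\tau)<0$, it gives $\tilde I(\tau)\le\tilde I(\tau_1)+e^{-cR}\mathsf m$. By hypothesis $I\le1$ at both ends. Moreover $e^{\varphi-\Lambda}\le1$, $e^{\varphi(\tau_1)}\cE(\tau_1)\le1$, and $\varphi$ varies by $O(R^{-5})$ on intervals of length $R^{-7}$. Hence
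\[
\mathsf m\le e^{C(\kappa R+R^{-5})}(1+e^{-cR}\mathsf m),
\]
which proves the proposition.
\end{proof}

Near equality forces the height to be almost homogeneous.

\begin{definition}\label{def:homog}
A model is \emph{$(\alpha,\varepsilon)$-homogeneous} if $\zeta\le\varepsilon$ and, for some $N>0$,
\[
\lambda<\Lambda,\qquad|\lambda-(\alpha-2)\tau+2\log N|\le\varepsilon\qquad\text{on }[7,15].
\]
\end{definition}

\begin{lemma}\label{lem:homog}
Let $2\le\alpha\le\bar\alpha$, and let $\varepsilon$ be small in terms of $\bar\alpha$. In an $(\alpha,\varepsilon)$-homogeneous model, $e^{\alpha\tau}\|f\|^2=(1+O(\varepsilon))N^2$ on $[9,13]$, and
\[
\int_9^{13}\big\|W+\tfrac\alpha2f\big\|^2d\tau\le C\varepsilon N^2,\qquad\int_9^{13}\big(\|Y\|^2+\|xf\|^2\big)d\tau\le CN^2 .
\]
The constants depend on $\bar\alpha$.
\end{lemma}
\begin{proof}
Use \eqref{eq:P} and \eqref{eq:I} with $\varphi=(\alpha-2)\tau-2\log N$. Then $\tilde I\le1+C\varepsilon$ on $[7,15]$, and every subinterval of length $R^{-7}$ contains a time with $\tilde I\ge1-C\varepsilon$. By \eqref{eq:I} there is a time in $[7,8]$ with $P\ge-C\varepsilon$, and a time in $[14,15]$ with $P\le C\varepsilon$.

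Integrating \eqref{eq:P} between these times gives the first integral bound, and $|P|\le C\varepsilon$ on $[8,14]$. Then $I=1+O(\varepsilon)$ there, by \eqref{eq:I}. The second integral bound follows from \eqref{eq:E4} and \eqref{eq:E5}.
\end{proof}

\section{Collapse or finite order}\label{sec:order}

We now pass from one scale to the next, letting the depth determine the new radius. If the depth always keeps up with $\Lambda$, the balls have a fixed size in the original coordinates. If it falls behind once, convexity keeps it behind for ever.

\subsection{Successive models}
In this subsection a prime marks the data of the new model.

\begin{lemma}\label{lem:next}
Consider a model of scale $i$ with $R\ge2R_*$ and $\lambda\ge R^2/12$ on $[1,16]$. Put
\[
S=2e^{-3/2}\sqrt{\lambda(3)},\qquad R'=e^2(S-R^{3/4}),\qquad\kappa'=e^{-2}\kappa+e^{-R/4},
\]
so that $\frac9{10}R\le R'\le e^2R$. If $\kappa'R'\le\varepsilon_0$, there is a model of scale $i+4$, radius $R'$ and bound $\kappa'$, called the \emph{successor}. Its reference is one of the $u_m$, in coordinates rotated by $O(e^{-R/2})$, and its piece is a restriction of the old one. It satisfies $\lambda'\ge R'^2/12$ on $[1,16]$. For $1\le\tau\le12$,
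\begin{equation}\label{eq:match}
\begin{aligned}
\cE(\tau+4)&\le(1+e^{-cR})\sup_{0\le s\le R^{-6}}\cE'(\tau-s),\\
\cE'(\tau)&\le\max\Big\{e^{-\Lambda'(\tau)},\ (1+e^{-cR})\sup_{0\le s\le R^{-6}}\cE(\tau+4-s)\Big\}.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Note that $R/8\le S\le R-5$. Let $t_0=-e^{-3}$, and let $u_m$ be the reference in use at $t_0$. Since $\cE(3)=e^{-S^2/(4|t_0|)}$, Proposition~\ref{prop:centre}(b) gives at this time
\[
q_m^2\le R^Ce^{-(S^2-|x|^2)/(4|t_0|)}\le e^{-cR^{3/2}}\qquad\text{for }|x|\le S_1:=S-\sqrt R .
\]
Form $\Psi$ with respect to $u_m$ on $[t_0,0)$, and note that $\Psi\le R^C$. By Lemma~\ref{lem:folds}(a) and the maximum principle over $B_{S_1}$,
\[
\Psi\le e^{C(t-t_0)}\Big(e^{-cR^{3/2}}+R^C\exp\big(\nu\big(\sqrt{1+|x|^2}-S_1\big)+C\nu^2(t-t_0)\big)\Big)
\]
for every $\nu\ge1$. Take for $\nu$ a small multiple of $R^{3/4}$. Then $\Psi\le e^{-cR^{3/2}}$ for $|x|\le S-\frac12R^{3/4}$, up to $t=0$. By Lemma~\ref{lem:folds}(b), $q_m\le e^{-cR^{3/2}}$ on a slightly smaller ball for $-e^{-4}\le t\le-e^{-20}$.

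Since the piece reaches $p$, the graph of $Du_m(\cdot,0)$ passes within $e^{-cR^{3/2}}$ of the origin. Rotate its tangent plane at the point nearest to the origin to $\{y=0\}$. By Proposition~\ref{prop:centre}(a) the rotation is $O(e^{-R/2})$, and the bound for $D^3u$ and $D^4u$ has increased by $O(e^{-R/2})$. Rescaling to scale $i+4$ multiplies that bound by at most $e^{-2}$, and radii by $e^2$. This gives the new model.

On the support of the new cut-off, Lemma~\ref{lem:compare} and \eqref{eq:change} compare the two heights, and the two weights agree up to a factor $1+O(e^{-cR})$. Where the new cut-off is not $1$, the old integral contributes at most $R^Ce^{-2R}e^{-\Lambda'}$. This proves \eqref{eq:match}.

Finally $\Lambda'(1)\ge\lambda(3)$. So \eqref{eq:match} and \eqref{eq:growth} give
\[
\lambda'\ge\lambda(3)-C(1+\varepsilon_0R^2)\ge\tfrac{99}{100}\lambda(3).
\]
Since $R'^2\le4e\lambda(3)$, this implies $\lambda'\ge R'^2/12$.
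\end{proof}

We say that a model with $\lambda\ge R^2/12$ \emph{advances} if $\lambda(3)\ge\Lambda(3)-1$. Otherwise it \emph{stalls}. If it advances, then $S\ge R-6$, and so
\begin{equation}\label{eq:advance}
R'\ge e^2R\,(1-2R^{-1/4})\ge7R .
\end{equation}

\begin{lemma}\label{lem:stall}
Suppose that a model stalls.
\begin{enumerate}[(a)]
\item $\lambda(\tau)\le(\tau-1)\lambda(3)$ on $[3,16]$. In particular $\lambda<\Lambda(6)$ on $[6,16]$.
\item On every subinterval of $[6,16]$ of length at least one, $\lambda$ is bounded below by its chord minus $C\zeta$.
\item The successor stalls, and $\lambda'(3)\le8\lambda(3)$.
\item $\lambda'(\tau)=\lambda(\tau+4)+O(\zeta)$ for $7\le\tau\le12$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{(a).} Put
\[
\varphi(\tau)=(\lambda(3)+1)(\tau-2)+\tfrac12C_2\kappa R^3(\tau-3)^2 .
\]
The tangent line of $\Lambda$ at $3$ is $\Lambda(3)(\tau-2)$, and the second derivative of $\Lambda$ is at least $R^2/2$. Hence, for small $\varepsilon_0$, we have $\varphi\le\Lambda$ on $[1,16]$ and $\varphi(1)\le0$. If $\varphi(\tau_2)\le\lambda(\tau_2)$ for some $\tau_2>3$, Proposition~\ref{prop:convex} would give $\varphi(3)<\lambda(3)+1$, which is false. So $\lambda<\varphi$ on $[3,16]$, and (a) follows from $\kappa R^3\le12\varepsilon_0\lambda(3)$.

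\emph{(b).} By (a), Proposition~\ref{prop:convex} applies to the chord minus $\frac12C_2\kappa R^3(\tau-\tau_1)(\tau_2-\tau)$.

\emph{(c).} By \eqref{eq:match} with $\tau=4$, \eqref{eq:growth} and (a),
\[
\lambda'(3)\le\lambda(8)+C(1+\varepsilon_0R^2)\le8\lambda(3).
\]
On the other hand $\Lambda'(3)\ge50\lambda(3)$, by the definition of $R'$.

\emph{(d).} We have $\zeta'\le C\zeta$. By (b), $\lambda(\tau-s)\ge\lambda(\tau)-CR^2s-C\zeta$ for $\tau\ge7$ and $0\le s\le1$, and likewise for $\lambda'$. Insert this into \eqref{eq:match}, and use $\lambda'<\Lambda'$.
\end{proof}

The radius of a model is tied to the flatness of the flow.

\begin{lemma}\label{lem:flat}\leavevmode
\begin{enumerate}[(a)]
\item If there is a model of scale $i$ and radius $R$, then $e_p(i)\le CR^{-2}$.
\item For every $\bar R$ there is $e_*=e_*(p,\bar R)>0$ with the following property. If $i$ is large and $e_p(i)\le e_*$, then there are models of scale $i$ of every radius $R\in[R_*,\bar R]$, with $\kappa=e^{-R/2}$. Moreover every model of scale $i$ and radius at most $\bar R$ has $\lambda\equiv\Lambda$.
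\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the flow in $\{|X|<\frac12\}$ belongs to the piece and has $|y|\le C\kappa$.

For (b), it suffices to consider a sequence with $e_p(i)\to0$ which converges to a plane. Lemma~\ref{lem:start} gives the required models, and also one of radius $\bar R^3$. In any other model, $\{y=0\}$ is within $C\kappa+o(1)$ of the limit plane. After a rotation in $O(n)$, the last assertion of Lemma~\ref{lem:compare} applies. So $|f|\le\omega$, and $\lambda\equiv\Lambda$.
\end{proof}

A \emph{chain} starts from a model given by Lemma~\ref{lem:flat}(b), and continues by taking successors as long as $R\ge2R_*$. The condition $\kappa'R'\le\varepsilon_0$ never fails along a chain. Indeed, $\kappa R$ is initially small, and at each step it increases by at most $e^2Re^{-R/4}$. While the models advance, these increments have a small sum by \eqref{eq:advance}. From the second stalled model on, Lemma~\ref{lem:stall}(c) gives $R'\le3R$, and so $\kappa'R'\le\frac12\kappa R+3Re^{-R/4}$.

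\subsection{Chains which always advance}
\begin{proposition}\label{prop:collapse}
If all models of some chain at $p$ advance, then $p$ is a sheet point.
\end{proposition}
\begin{proof}
Let $R_j$ be the radii and $r_j=e^{-2j}r_0$ the length scales. Constants may now depend on the chain. By \eqref{eq:advance}, $R_jr_j$ decreases to a positive limit. The rotations are summable. So in the original coordinates all the references and centres are graphs over one ball of fixed size. The pieces contain the whole flow in a fixed neighbourhood of $p$, since each is a restriction of the preceding one.

Use Proposition~\ref{prop:centre}(a) and interior estimates. At its own scale, the $j$-th reference differs from the next one, and from its centre, by at most $R_j^{C_l}e^{-R_j}$ in $C^l$, for every $l$. Returning to the original coordinates costs only a power of $r_j^{-1}\le CR_j$. Hence the references have uniformly bounded derivatives in space and time, and their graphs at $t=0$ converge smoothly to a Legendrian disc.

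When $1\le\tau<5$ in the $j$-th model, let $D_t$ be the graph of $DU(\cdot,t)$. Then $D_t$ is $O(|t|)$-close to the projection of the limit disc in every $C^l$. Since $\lambda\ge R_j^2/12$, Proposition~\ref{prop:centre}(b) gives $q\le e^{-cR_j^2}$ for $|x|\le cR_j$. As $R_j^2\ge c/|t|$ in the original time, this is Definition~\ref{def:sheet}(c).

The normalisation changes $z$ by $O(|t|)$, and the pieces project onto the ball. So near $p$ the set $\Sigma_T$ is the limit disc. In each model choose a time at which $\int(q+\beta)\,d\mu_t\le e^{-cR_j}$ over $B_{R_j/2}$. By Lemma~\ref{lem:degree}, the Gaussian area at this time, centred at any point of the disc near $p$, is $\mathsf Q_j+o(1)$. Thus $\mathsf Q_j$ is eventually constant and equals $\Theta$ at all these points. The same lemma gives Definition~\ref{def:sheet}(b) along the chosen times. The measures converge as $t\to0$, because $\frac d{dt}\int\psi^2d\mu_t$ is bounded above for every smooth $\psi$ on $M$.
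\end{proof}

\subsection{Chains which stall}
\begin{proposition}\label{prop:order}
Let $p$ be flat and not a sheet point. Then there is $\alpha(p)\in[2,\infty)$ with the following property. For every $\varepsilon>0$ there are $e_1>0$ and $i_0$ such that, whenever $i\ge i_0$ and $e_p(i)\le e_1$, there is an $(\alpha(p),\varepsilon)$-homogeneous model at $p$ whose scale lies in $[i-12,i-9]$.
\end{proposition}
\begin{proof}
There are chains starting at arbitrarily late scales, and by Proposition~\ref{prop:collapse} each of them stalls. Number the models of a chain by $j=0,1,\dots$ from the first stalled one. Put $s_j=\lambda_j(7)$ and $d_j=s_{j+1}-s_j$. By Lemma~\ref{lem:stall}, $s_j$ is comparable to $R_j^2$, and
\[
\lambda_j(11)=s_{j+1}+O(\zeta_j),\qquad\lambda_j(15)=s_{j+2}+O(\zeta_j).
\]
Lemma~\ref{lem:stall}(b) therefore gives
\begin{equation}\label{eq:d}
d_{j+1}\le d_j+C\zeta_j .
\end{equation}
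It also shows that the $j$-th model is $(\alpha,C\varepsilon)$-homogeneous if $\zeta_j\le\varepsilon$ and both $d_j$ and $d_{j+1}$ are within $2\varepsilon$ of $4(\alpha-2)$.

\emph{The errors.} We have $\zeta_j\le C\varepsilon_0s_j$. By \eqref{eq:d} the ratios $x_j=d_j/s_j>-1$ satisfy
\[
x_{j+1}\le\frac{x_j+C\varepsilon_0}{1+x_j}.
\]
For small $\varepsilon_0$ this gives $x_j\le\frac1{100}$ when $j\ge200$. Hence $R_j\le C(1.01)^{j-l}R_l$ for $l\le j$. Since $\kappa_j=e^{-2j}\kappa_0+\sum_{l<j}e^{-2(j-1-l)}e^{-R_l/4}$, we obtain
\begin{equation}\label{eq:zeta}
\zeta_j\le CR_0^2e^{-j}+Cs_j^{-3/2}.
\end{equation}

It follows that for every $\varepsilon>0$ there is $R_\varepsilon\ge4R_*$ with the following property.
\begin{enumerate}
\item[$(*)$] On a stretch of the chain on which $R_j\ge R_\varepsilon$ and $R_0^2e^{-j}\le1/R_\varepsilon$, we have $\zeta_j\le\varepsilon$. On such a stretch $d_j$ cannot increase across an interval of length $\varepsilon$ disjoint from $(-\varepsilon,\varepsilon)$.
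\end{enumerate}
Indeed, while $d_j$ lies in such an interval, $s_j$ moves monotonically in steps of at least $\varepsilon$. So the errors \eqref{eq:zeta} during a crossing add up to at most $C/(\varepsilon R_\varepsilon)$, and \eqref{eq:d} applies.

\emph{Case 1: some chain is infinite and has $R_j\to\infty$.} By $(*)$, for every $\varepsilon$, the sequence $d_j$ is bounded above and has a limit. The limit is non-negative because $s_j\to\infty$. Also $\zeta_j\to0$. The assertion holds with $\alpha=2+\frac14\lim d_j$.

\emph{Case 2: there is no such chain.} We prove the assertion with $\alpha=2$. Every chain either ends, or has bounded radii along a subsequence. A stalled model does not have $\lambda\equiv\Lambda$, so Lemma~\ref{lem:flat}(b) gives $\limsup e_p(i)>0$.

Let $e_*=e_*(p,2R_\varepsilon)$, decreased so that $e_*<\limsup e_p(i)$. Let $J$ be large in terms of $e_*$ and $\varepsilon$. Consider a large $i$ with $e_p(i)\le e_*/4$, and let $i'<i$ be the last scale with $e_p(i')\ge e_*/2$. By \eqref{eq:slow},
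\[
e_p\ge e_*/3\ \text{ on }[i',i'+8J],\qquad e_p\le e_*\ \text{ on }[i',i+8J].
\]
Start a chain of radius $2R_\varepsilon$ at scale $i'$. By Lemma~\ref{lem:flat}(b), its radii stay above $R_\varepsilon$ as long as $e_p\le e_*$.

By Lemma~\ref{lem:flat}(a), its first $J$ radii are at most $Ce_*^{-1/2}$. So it stalls within a number of steps independent of $J$, and $0\le s_j\le C/e_*$ during the first $J$ steps. In the second half of these steps, $R_0^2e^{-j}\le1/R_\varepsilon$, and $d_j\le\varepsilon$ at least once. By $(*)$, $d_j\le2\varepsilon$ from then on, up to and beyond scale $i$.

Suppose that $d_j\le-2\varepsilon$ at a step whose scale lies in $[i-12,i]$. By $(*)$, $d_j\le-\varepsilon$ from then on, until the radius falls below $R_\varepsilon$. This must happen, and at that moment $e_p>e_*$, by Lemma~\ref{lem:flat}(b). The preceding $J$ steps lie after scale $i$, and $e_p\ge e_*/2$ on them by \eqref{eq:slow}. Hence $s_j\le C/e_*$ on these steps, although $s_j$ decreases by $\varepsilon J$. This is impossible for large $J$.

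Thus $|d_j|\le2\varepsilon$ at the scales in $[i-12,i]$. The assertion follows with $e_1=e_*/4$, after renaming $\varepsilon$.
\end{proof}

\section{The singular set of the final slice}\label{sec:final}

By Lemma~\ref{lem:box}, any point of $\Sigma_T$ in the interior of the box of $p$ satisfies $|z|\le C_1|X|^2$. So $\pi$ is bi-Lipschitz on every sufficiently small subset of $\Sigma_T$ on which $r_p$ is bounded below. Countably many such subsets cover $\Sigma_T$. We may therefore estimate dimensions in the leaf spaces.

\subsection{Flat points}
We use the following covering lemma \cite[Section~3.4, Lemma~3]{Si}. Suppose that, for every $X\in\mathsf E\subset\R^{2n}$ and all $r\le r_0$, the part of $\mathsf E$ within distance $r$ of $X$ lies within $\delta r$ of an affine $(n-1)$-plane through $X$. Then $\dim\mathsf E\le n-1+o(1)$, where $o(1)$ depends only on $n$ and $\delta$ and tends to zero with $\delta$. By a countable decomposition, $r_0$ may depend on $X$.

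\begin{proposition}\label{prop:dimension}
The flat points of $\cS$ form a set of Hausdorff dimension at most $n-1$.
\end{proposition}
\begin{proof}
It suffices to treat the points with $\alpha(p)\le\bar\alpha$. Fix $\delta>0$, and let $\varepsilon$ be small in terms of $\delta$ and $\bar\alpha$. Constants may now depend on $\delta$ and $\bar\alpha$, but not on $\varepsilon$.

Cover these points by countably many sets $\mathsf E$ with the following properties. On $\mathsf E$ the chart and the integer $\Theta$ are constant, and $\alpha$ varies by at most $\varepsilon$. The numbers $r_p$, $e_1$ and $1/i_0$ are bounded below. The diameter of $\mathsf E$ is so small that the local flows of its points coincide near $\mathsf E$. We show that $\pi(\mathsf E)$ satisfies the hypothesis of the covering lemma. Since $\delta$ is arbitrary, this proves the proposition.

Suppose that the hypothesis fails at $p^0\in\mathsf E$. Then along a sequence of scales $i\to\infty$ there are $p^1,\dots,p^n\in\mathsf E$ whose rescaled projections $X^l$ are bounded, each at distance at least $c$ from the span of the preceding ones. Pass to a subsequence on which the $X^l$ converge and the flow converges to a cone $\cC$.

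By Huisken's monotonicity formula, the density of $\cC$ at $\lim X^l$ is at least $\Theta(p^l)=\Theta(p^0)$. So $\cC$ is invariant under translation along these $n$ vectors, and is a multiple of their span. Hence $e_{p^l}(i)\to0$ for $l=0,\dots,n$. For large $i$, Proposition~\ref{prop:order} gives an $(\alpha(p^l),\varepsilon)$-homogeneous model at each $p^l$.

Rescale these models to scale $i$. Then Lemma~\ref{lem:homog} applies to each of them for $-1\le t\le-1/e$. Let $N$ be the largest of their constants $N_l$. By the bound for $\|xf\|$ there is $L=L(\bar\alpha)$ such that, for an index with $N_l=N$,
\begin{equation}\label{eq:lower}
\iint_{B_L\times[-1/2,-1/e]}(f^l)^2\ge cN^2 .
\end{equation}

All the radii are at least $\varepsilon^{-1/3}$, and for large $i$ the pieces coincide over $B_{3L}$. In each model the plane $\{y=0\}$ is within $C\varepsilon$ of $\cC$. After rotations in $O(n)$, Lemma~\ref{lem:compare} and \eqref{eq:change} apply with $\epsilon=C\varepsilon$. The error $\omega$ is harmless, since $N_l\ge e^{-CR^2}$ in a model of radius $R$. Thus in $L^2$ over $B_{2L}\times[-\frac34,-1/e]$, the triples $(f^l,Y^l,\sigma^l)$ differ by $O(\varepsilon N)$ from the triple $(f,Y,\sigma)$ of $p^0$.

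Put $\alpha=\alpha(p^0)$, and let $x^l$ be the $x$-coordinate of $p^l$. Since $\kappa\le\varepsilon$, Lemma~\ref{lem:homog} gives, in the same space,
\begin{equation}\label{eq:split}
|t|\sigma-\tfrac12(x-x^l)\cdot Y+\tfrac\alpha2f=O(\sqrt\varepsilon\,N),\qquad l=0,\dots,n .
\end{equation}
Subtracting the equation for $l=0$ gives $x^l\cdot Y=O(\sqrt\varepsilon N)$, and hence $Y=O(\sqrt\varepsilon N)$.

Apply the energy inequality for $|Y|^2$, using Proposition~\ref{prop:centre}(c) for the jumps. It gives $\beta=O(\sqrt\varepsilon N)$ in $L^2$ over $B_L\times[-\frac12,-1/e]$. By \eqref{eq:f} the same holds for $\sigma$. By \eqref{eq:split} and $\alpha\ge2$ it also holds for $f$. For small $\varepsilon$ this contradicts \eqref{eq:lower}.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Proposition~\ref{prop:dimension} it remains to treat the points which are not flat. Cover $\Sigma_T$ by finitely many boxes as in Lemma~\ref{lem:box}, and consider the projected flow in one of them. If $p$ in this box is not flat, then no tangent flow of the projected flow at $\pi(p)$ is a multiple of a plane, since each contains a tangent cone of $p$. These tangent flows are therefore invariant along at most $n-1$ spatial directions. By the stratification theorem of \cite{Wh1}, the points of a fixed time slice with this property form a set of dimension at most $n-1$.
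\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
\emph{(i).} The limit measure exists, as noted in the proof of Proposition~\ref{prop:collapse}, and is supported in $\Sigma_T$. By (D) it is at most $C\cH^n$, so it does not charge $\cS$. On $\cR$ it is given by Definition~\ref{def:sheet}(b).

\emph{(ii).} By Definition~\ref{def:sheet}(c), each cone $\cC_j$ in (T) is supported in the tangent plane of $\pi(\Sigma_T)$. So it is a multiple of this plane. By (T) the multiplicities and the angles depend only on $p$, and they determine the tangent flow.

\emph{(iii).} The function $\Theta$ is locally constant on the open set $\cR$, so the hypothesis gives $\Theta=1$ on $\cR$. The local regularity theorem of White \cite{Wh2}, applied to the projected local flow, gives smooth convergence near each point of $\cR$. By \eqref{eq:local} the Legendrian lift converges smoothly as well.
\end{proof}

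\begin{proof}[Proof of Theorem~\ref{thm:C}]
Replace the prequantum bundle by a power with trivial holonomy along $L_0$. With a suitable fibre length, its circle bundle is a compact $\eta$-Einstein Sasakian manifold with $K=-2$ and leaf space $N$. The immersion $L_0$ lifts to a closed Legendrian immersion. With $\theta$ the Lagrangian angle, $L_t$ lifts to a solution of \eqref{eq:flow}.

The final slice of $L_t$ is $\pi(\Sigma_T)$, and $\pi(\cS)$ is closed and has dimension at most $n-1$. By Lemma~\ref{lem:box} and compactness, each fibre meets $\Sigma_T$ in finitely many points. Over a point outside $\pi(\cS)$ all of them are sheet points, which proves the theorem.
\end{proof}

\begin{thebibliography}{CQZ3}
\bibitem[AN]{AN} S.~Agmon and L.~Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. \textbf{20} (1967).
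\bibitem[AV]{AV} G.~Alessandrini and S.~Vessella, \emph{Remark on the strong unique continuation property for parabolic operators}, Proc. Amer. Math. Soc. \textbf{132} (2004).
\bibitem[Al]{Al} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.
\bibitem[An]{An} S.~Angenent, \emph{Parabolic equations for curves on surfaces. II}, Ann. of Math. \textbf{133} (1991).
\bibitem[BK]{BK} R.~H. Bamler and B.~Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem[Br]{Br} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem[BDF]{BDF} C.~Brena, C.~De Lellis and F.~Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.
\bibitem[CQZ1]{CQZ1} S.-C. Chang, H.~Qiu and L.~Zhang, \emph{Height-localised monotonicity and tangent structures for Legendrian mean curvature flow in Sasakian manifolds}, arXiv:2611.39447.
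\bibitem[CQZ2]{CQZ2} S.-C. Chang, H.~Qiu and L.~Zhang, \emph{Local regularity and the first singular time of Legendrian mean curvature flow}, arXiv:2611.39451.
\bibitem[CQZ3]{CQZ3} S.-C. Chang, H.~Qiu and L.~Zhang, \emph{Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow}, arXiv:2612.01630.
\bibitem[DS]{DS} C.~De Lellis and E.~Spadaro, \emph{Regularity of area minimizing currents II: center manifold}, and \emph{III: blow-up}, Ann. of Math. \textbf{183} (2016).
\bibitem[DHW]{DHW} G.~Drugan, W.~He and M.~W. Warren, \emph{Legendrian curve shortening flow in $\R^3$}, Comm. Anal. Geom. \textbf{26} (2018).
\bibitem[Ec]{Ec} K.~Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.
\bibitem[Fe]{Fe} F.~J. Fern\'andez, \emph{Unique continuation for parabolic operators. II}, Comm. Partial Differential Equations \textbf{28} (2003).
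\bibitem[Gh]{Gh} S.~Ghosh, \emph{Lagrangian mean curvature flow of surfaces with mean curvature bound}, arXiv:2503.22918.
\bibitem[LS]{LS} Y.~Li and G.~Sz\'ekelyhidi, \emph{Singularity formations in Lagrangian mean curvature flow}, arXiv:2410.22172.
\bibitem[Li]{Li} G.~M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.
\bibitem[LSS]{LSS} J.~D. Lotay, F.~Schulze and G.~Sz\'ekelyhidi, \emph{Neck pinches along the Lagrangian mean curvature flow of surfaces}, arXiv:2208.11054.
\bibitem[Ne]{Ne} A.~Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. \textbf{168} (2007).
\bibitem[NH]{NH} \emph{No hairs form under planar curve shortening flow}, preprint, arXiv:2612.11679.
\bibitem[Po]{Po} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations \textbf{21} (1996).
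\bibitem[Si]{Si} L.~Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
\bibitem[Sm]{Sm} K.~Smoczyk, \emph{Closed Legendre geodesics in Sasaki manifolds}, New York J. Math. \textbf{9} (2003).
\bibitem[Wh1]{Wh1} B.~White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).
\bibitem[Wh2]{Wh2} B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. \textbf{161} (2005).
\end{thebibliography}

\end{document}
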